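\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\mdim}{\mathrm{mdim}}
\newcommand{\widim}{\mathrm{Widim}}
\newcommand{\idim}{\mathrm{idim}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\area}{\mathrm{Area}}
\newcommand{\sing}{\mathrm{Sing}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\im}{\mathrm{Im}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
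\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Mean dimension of the space of pseudo-holomorphic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let an amenable group act cocompactly on an almost Hermitian manifold.
We prove that the space of pseudo-holomorphic curves having area at most $\Lambda$ in every unit ball has mean dimension $O(\Lambda^2)$.
The exponent is optimal.
Nothing is assumed about integrability, genericity, genus or singularities.
This confirms, for pseudo-holomorphic curves, Gromov's expectation that such spaces of subvarieties have finite mean dimension.
The proof uses the variational principle for mean dimension with potential to replace arbitrary curves by random ones.
As a by-product, the genus of a simple pseudo-holomorphic curve in any closed almost Hermitian manifold is at most a constant times the square of its area.
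\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}

This paper applies the ergodic-theoretic approach to mean dimension to a geometric problem.
It rests on two lines of earlier work.

\begin{itemize}
\item \textbf{Spaces of subvarieties \cite{Gromov}:}
Let an amenable group $\Gamma$ act cocompactly by isometries on a manifold $W$.
Gromov considered spaces of locally bounded subvarieties of $W$ which satisfy an elliptic equation, such as minimal, complex analytic or pseudo-holomorphic ones.
He expected their mean dimension to be finite.
He proved this for $n$-dimensional complex analytic subvarieties with volume at most $\Lambda$ in unit balls, and suggested $\Lambda^{n+1}$ as the true order.
This is the order of the dimension of Chow varieties (see \cite{Lehmann}).
A general almost complex manifold has no nonconstant local holomorphic functions, so its curves have no defining equations.
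To our knowledge even finiteness was open in this case.

\item \textbf{Variational principle with potential \cite{LT, Tsukamoto potential}:}
Lindenstrauss and Tsukamoto \cite{LT} bounded mean dimension by the rate distortion dimensions of invariant measures, by means of a dynamical version of Frostman's lemma.
Tsukamoto \cite{Tsukamoto potential} introduced mean dimension with potential and extended the theory to it.
His motivation was the formula for the mean dimension of Brody curves \cite{MT, Tsukamoto Brody}, which can be written as a supremum of integrals over invariant measures.
He later proved an inequality of Ruelle type for each random Brody curve \cite{Tsukamoto random}.
\end{itemize}

Brody curves are uniformly Lipschitz maps from a fixed domain, so they obey uniform elliptic estimates.
Curves of bounded area do not.
For example, the curves $w^2=\delta\, p(z)$, where $p$ is a polynomial and $\delta$ is small enough depending on $p$, have bounded area in the unit ball of $\C^2$, while their genus and their number of singular points there can be arbitrarily large.
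We will see that the variational principle removes this difficulty.

\subsection{The space of pseudo-holomorphic curves} \label{subsection: setting}

Throughout the paper $(W,J,g)$ is a connected smooth almost Hermitian manifold of real dimension $2N\geq 4$.
A countable amenable group $\Gamma$, possibly finite, acts on $W$ properly discontinuously and cocompactly, preserving $J$ and $g$.
We denote open balls by $B(x,s)$. Logarithms are natural.

A \textbf{$J$-curve} is the image $M$ of a proper $J$-holomorphic map $\iota:\Sigma\to W$ which is injective outside a closed discrete subset of $\Sigma$.
Here $\Sigma$ is a Riemann surface without boundary. It may be empty, disconnected or noncompact.
For $\Lambda>0$ we set
\[ \M_\Lambda=\{\text{$J$-curves } M \mid \area(M\cap B(x,1))\leq \Lambda \text{ for all } x\in W\}. \]
With the topology of local Hausdorff convergence this is a compact metrizable space (\S\ref{subsection: curves}), and $\Gamma$ acts on it.
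We fix a relatively compact open set $D\subset W$ with $\Gamma D=W$ and define a Borel function
\[ \psi(M)=\area(M\cap D)^2. \]

Next we recall the definition of \cite{Tsukamoto potential}, written for the group $\Gamma$.
Let $\Gamma$ act continuously on a compact metric space $(\X,\rho)$, and let $\varphi:\X\to\mathbb{R}$ be continuous.
A continuous map on $\X$ is an \textbf{$\eps$-embedding} if its fibers have diameter less than $\eps$.
Let $\widim_\eps(\X,\rho,\varphi)$ be the infimum of $\max_x(\dim_{f(x)}K+\varphi(x))$ over $\eps$-embeddings $f$ into finite simplicial complexes $K$.
Here $\dim_yK$ is the largest dimension of a simplex containing $y$.
For a finite set $F\subset\Gamma$ put $\rho_F(x,y)=\max_{\gamma\in F}\rho(\gamma x,\gamma y)$ and $S_F\varphi(x)=\sum_{\gamma\in F}\varphi(\gamma x)$.
Fix a left F\o lner sequence $F_n$. The \textbf{mean dimension with potential} is
\[ \mdim(\X,\Gamma,\varphi)=\lim_{\eps\to0}\mdim_\eps(\X,\Gamma,\varphi), \]
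where
\[ \mdim_\eps(\X,\Gamma,\varphi)=\limsup_{n\to\infty}\frac{\widim_\eps(\X,\rho_{F_n},S_{F_n}\varphi)}{|F_n|}. \]
For $\varphi=0$ this is the mean dimension $\mdim(\X,\Gamma)$.
If moreover $\Gamma$ is trivial, it is the covering dimension.
We denote the set of invariant Borel probability measures by $\mathscr{M}^\Gamma(\X)$.

\subsection{Statement of the main result}

\begin{theorem}[\textbf{Main result}] \label{main theorem}
There is a constant $C$, depending only on $(W,J,g)$, the action and $D$, with the following property.
For every $\Lambda>0$, every nonempty closed invariant set $\X\subset\M_\Lambda$ and every continuous $\varphi:\X\to\mathbb{R}$,
\[ \mdim(\X,\Gamma,\varphi)\leq\sup_{\mu\in\mathscr{M}^\Gamma(\X)}\int_\X(\varphi+C\psi)\,d\mu. \]
In particular $\mdim(\M_\Lambda,\Gamma)\leq C'\Lambda^2$ with $C'$ independent of $\Lambda$.
\end{theorem}

The case of the trivial group reads as follows.

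\begin{corollary}
In a closed almost Hermitian manifold, the space of all $J$-curves of area at most $\Lambda$ has covering dimension at most $C\Lambda^2$.
\end{corollary}

\begin{example}
The exponent $2$ cannot be lowered.
Let $\Gamma=\mathbb{Z}^2$ act on $W=\C P^2\times\C$ by translations.
Let $K$ be a closed ball of real dimension $k(k+3)$ in the space of smooth plane curves of degree $k$.
The map $(Z_\gamma)_{\gamma}\mapsto\bigcup_\gamma Z_\gamma\times\{\gamma\}$ embeds the full shift $K^\Gamma$ into $\M_\Lambda$ with $\Lambda=O(k)$.
Hence $\mdim(\M_\Lambda,\Gamma)\geq k(k+3)$.
This persists under any invariant perturbation of $J$ away from $\C P^2\times\mathbb{Z}^2$.
\end{example}

The estimates behind Theorem \ref{main theorem} also give a bound of Castelnuovo type.

\begin{theorem} \label{theorem: genus}
Let $(W,J,g)$ be a closed almost Hermitian manifold.
There is a constant $C$ such that every simple $J$-holomorphic map $\iota:\Sigma\to W$ from a closed connected Riemann surface satisfies
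\[ \mathrm{genus}(\Sigma)\leq C\cdot\area(\iota(\Sigma))^2. \]
\end{theorem}

\begin{remark}
Whether an area bound implies a genus bound is the question studied by Doan and Walpuski \cite{DW}.
The answer was known to be positive for projective manifolds, in real dimension four (by the adjunction formula), and under genericity or rigidity hypotheses on $J$; see \cite{DW}.
Theorem \ref{theorem: genus} answers it for every $J$.
\end{remark}

\subsection{Main ingredients of the proof} \label{subsection: ingredients}

Let $\Gamma$ act on $(\X,\rho)$ as above, and let $\Phi:\X\to[0,1]^m$ be continuous.
For $F\subset\Gamma$ put $\Phi^F(x)=(\Phi(\gamma x))_{\gamma\in F}$.
For a finite partition $\mathcal{P}$ put $\mathcal{P}^F=\bigvee_{\gamma\in F}\gamma^{-1}\mathcal{P}$, and let $h_\mu(\mathcal{P})=\lim H_\mu(\mathcal{P}^{F_n})/|F_n|$ for $\mu\in\mathscr{M}^\Gamma(\X)$.
Let $\D_k$ be the pull-back by $\Phi$ of the partition of $\mathbb{R}^m$ into half-open dyadic cubes of side $2^{-k}$.
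The \textbf{information dimension rate}
\[ \idim(\mu,\Phi)=\limsup_{k\to\infty}\frac{h_\mu(\D_k)}{k\log2} \]
will play the role that rate distortion dimension plays in \cite{Tsukamoto potential}.
Let $\var_\eps(\varphi)$ be the supremum of $|\varphi(x)-\varphi(y)|$ over $\rho(x,y)<\eps$.

\begin{theorem}[Dynamical Frostman's lemma] \label{theorem: Frostman}
If $\Phi^\Gamma$ is an $\eps$-embedding then
\[ \mdim_\eps(\X,\Gamma,\varphi)\leq\var_\eps(\varphi)+\sup_{\mu\in\mathscr{M}^\Gamma(\X)}\left(\idim(\mu,\Phi)+\int_\X\varphi\,d\mu\right). \]
\end{theorem}

This is an adaptation of \cite{LT, Tsukamoto potential} to amenable groups, and its proof follows theirs.
Related statements appear in \cite{HY} for $\mathbb{Z}^k$ and in \cite{GPW} for Meyerovitch's dynamical dimension.
What matters for us is that \emph{the measure is chosen before the scale}.
So we may fix a typical curve and then let the scale tend to zero, and the local estimates need not be uniform in the curve.

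From now on let $\X\subset\M_\Lambda$ be closed and invariant.
For $0<\delta<1$ choose a maximal $\delta/2$-separated set $\mathcal{N}_\delta\subset\overline{D}$ and define
\[ \Phi_\delta=(\Phi_p)_{p\in\mathcal{N}_\delta},\qquad \Phi_p(M)=\min(\dist(p,M),\delta). \]
A singular point of $M$ influences only a bounded number of the coordinates $\Phi_p$.
Hence singular points are harmless if there are few of them on average.

\begin{theorem}[$\subset$ Theorem \ref{theorem: singular refined}] \label{theorem: singular}
For every $\mu\in\mathscr{M}^\Gamma(\X)$, the expected number of singular points of $M$ in $D$ is at most $C\int\psi\,d\mu$.
\end{theorem}

Next we show that about $\psi(M)$ sample points per fundamental domain, known with precision $\eps$, determine the regular part of a random curve with precision $\eps^{1-o(1)}$.
Together with Theorem \ref{theorem: singular} this gives the following.

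\begin{theorem}[Ruelle-type inequality] \label{theorem: Ruelle}
For every $\mu\in\mathscr{M}^\Gamma(\X)$ and $0<\delta<1$,
\[ \idim(\mu,\Phi_\delta)\leq C\int_\X\psi\,d\mu. \]
The constant $C$ is independent of $\Lambda$, $\X$, $\mu$ and $\delta$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main theorem}]
If $\Phi_\delta^\Gamma(M)=\Phi_\delta^\Gamma(M')$, then each of $M$ and $M'$ lies in the closed $\delta$-neighborhood of the other.
Given $\eps>0$, it follows by compactness that $\Phi_\delta^\Gamma$ is an $\eps$-embedding for small $\delta$.
Combine Theorems \ref{theorem: Frostman} and \ref{theorem: Ruelle} and let $\eps\to0$.
The last assertion holds because finitely many unit balls cover $D$.
\end{proof}

Theorems \ref{theorem: genus}, \ref{theorem: singular} and \ref{theorem: Ruelle} come from one observation.
The map sending two nearby points of $W$ to the direction of their secant is holomorphic up to a \emph{bounded} error, although its derivative blows up at the diagonal.
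This lets us imitate, on an almost complex manifold, Skoda's potential of an analytic set \cite{Skoda} and the positivity that underlies Demailly's self-intersection inequalities \cite{Demailly}.

\subsection{Future directions}

We prove nothing about general minimal subvarieties.
The positivity in Lemma \ref{lemma: pointwise} (3) uses the complex structure, and the analogue of Theorem \ref{theorem: genus} fails for minimal surfaces.
It would also be interesting to know for which non-integrable $J$ the mean dimension of $\M_\Lambda$ is positive.

\subsection{Organization of the paper}

Section \ref{section: preliminaries} collects facts on $J$-curves and on averages.
Theorem \ref{theorem: Frostman} is proved in \S\ref{section: Frostman}.
In \S\ref{section: secant} we establish an energy inequality and deduce Theorems \ref{theorem: singular} and \ref{theorem: genus}.
Theorem \ref{theorem: Ruelle} is proved in \S\ref{section: Ruelle}.

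\section{Geometric preliminaries} \label{section: preliminaries}

The letters $c$ and $C$ denote positive constants which depend only on $(W,J,g)$, the action, $D$ and auxiliary objects fixed once and for all.
They never depend on $\Lambda$ or on a curve.

\subsection{Pseudo-holomorphic curves} \label{subsection: curves}

We use three known facts.

\textbf{Local form} \cite{MW}.
Near a point of $\Sigma$ the smooth map $\iota$ has the Taylor expansion $\iota(t)=t^m\mathbf{a}+O(|t|^{m+1})$ with $m\geq1$ and $\mathbf{a}\in\C^N\setminus\{0\}$, in coordinates in which $J$ is standard at the origin.
For $p\in M$ let $\theta(p)$ be the sum of the numbers $m$ over $\iota^{-1}(p)$. Then
\begin{equation} \label{eq: density}
\area(M\cap B(p,s))=(\theta(p)+o(1))\pi s^2\qquad(s\to0).
\end{equation}
The set $\sing(M)=\{\theta\geq2\}$ is closed and discrete, and $M_\reg=M\setminus\sing(M)$ is a smooth embedded surface.

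\textbf{Monotonicity} \cite{Allard}.
The mean curvature of $J$-curves is bounded in terms of the derivative of $J$.
Hence, for a $J$-curve $M$ in an open set containing $B(x,1)$ and for $0<s\leq1$,
\begin{equation} \label{eq: monotonicity}
\area(M\cap B(x,s))\leq Cs^2\area(M\cap B(x,1)).
\end{equation}
If $x\in M$, the left-hand side is at least $cs^2$.

\textbf{Regularity} \cite{DSS} (see also \cite{DW}).
The support of a closed locally integral $2$-current with $J$-invariant, positively oriented tangent planes is a $J$-curve.

By the Federer--Fleming theorem, any sequence in $\M_\Lambda$ has a subsequence which converges to such a current.
By monotonicity the supports converge too.
So $\M_\Lambda$ is compact, and $\area(M\cap U)$ is lower semicontinuous in $M$ for every open $U$.
In particular the area measure $\|M\|$ is a Borel function of $M$.

We say that $M_k\to M$ \textbf{strongly} if $M_k\to M$ in $\M_\Lambda$ and $\|M_k\|\to\|M\|$ vaguely.
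This excludes convergence with multiplicity.
Write $\mathbb{D}_s=\{z\in\C\mid|z|<s\}$.

\begin{lemma} \label{lemma: chart}
Let $M_k\to M$ strongly and $p\in M_\reg$.
On an arbitrarily small neighborhood of $p$ there are coordinates $(z,w)\in\mathbb{D}_3\times(\text{a ball of }\C^{N-1})$, centered at $p$ and smooth up to the boundary, with the following properties.
\begin{enumerate}
\item $M=\{w=0\}$, and $z$ is a holomorphic coordinate on $M$.
\item For large $k$, $M_k$ is the graph of a map $v_k:\mathbb{D}_3\to\C^{N-1}$, and $v_k\to0$ in $C^2$.
\item There are holomorphic maps $h_k:\mathbb{D}_3\to\C^{N-1}$ with $\frac12|h_k|\leq|v_k|\leq2|h_k|$.
\end{enumerate}
\end{lemma}

We call these coordinates a \textbf{standard chart}.

\begin{proof}
A holomorphic coordinate on $M$ and a complex frame of its normal bundle give coordinates satisfying (1) in which $J=\sqrt{-1}+O(|w|)$.
Allard's regularity theorem \cite{Allard} and elliptic regularity give (2).

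Statement (3) is the similarity principle (cf.\ \cite{FHS}).
The graph of $v_k$ has $J$-invariant tangent planes, so $\bar\partial v_k=O(|v_k|)$.
Thus $\bar\partial v_k=B_kv_k$ with measurable matrices $B_k$ bounded independently of $k$.
Let $T$ be the Cauchy transform of a small disc, independent of $k$.
The equation $G_k=1+T(B_kG_k)$ is solved by iteration, and its solution belongs to $W^{1,4}$ and satisfies $|G_k-1|\leq1/2$.
Then $h_k=G_k^{-1}v_k$ is holomorphic. Finally rescale $z$.
\end{proof}

We will also use the following consequence of the Cauchy--Schwarz inequality.
If a Lipschitz function $f$ has mean $m(s)$ on the circle $|z|=s$, then
\begin{equation} \label{eq: capacity}
\int_{s<|z|<t}|df|^2\geq\frac{2\pi\,(m(t)-m(s))^2}{\log(t/s)}.
\end{equation}
The left-hand side is conformally invariant.

\subsection{Stationary pairs}

Fix a smooth compactly supported $\zeta\geq0$ on $W$ with $\sum_\gamma\zeta\circ\gamma=1$.
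Fix a relatively compact open set $Q\supset\overline D\cup\supp\zeta$, and let $Q'$ be its open $1$-neighborhood. Set
\[ \alpha(M)=\area(M\cap Q'). \]
Finitely many translates of $D$ cover $Q'$. So every invariant measure $\mu$ satisfies
\begin{equation} \label{eq: alpha}
\int\alpha^2\,d\mu\leq C\int\psi\,d\mu.
\end{equation}

A \textbf{stationary pair} is a random element $(M,M')$ of $\M_\Lambda\times\M_\Lambda$ whose law is invariant under the diagonal action.
Let $G\geq0$ be a function on $M'_\reg$ which depends measurably and equivariantly on $(M,M')$. We set
\[ \langle G\rangle=\E\int_{M'}\zeta G. \]
Functions on curves are always integrated with respect to area.
Only finitely many $\zeta\circ\gamma$ are nonzero on a given relatively compact set $K$, so
\begin{equation} \label{eq: comparison}
\E\int_{M'\cap K}G\leq C_K\langle G\rangle.
\end{equation}
If $\beta$ is a $1$-form on $W$ which depends measurably and equivariantly on $(M,M')$ and has uniformly bounded Lipschitz norm, then
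\begin{equation} \label{eq: Stokes}
\E\int_{M'}\zeta\,d\beta=0.
\end{equation}
Indeed, by Stokes' theorem and stationarity, the negative of the left-hand side is
\[ \sum_\gamma\E\int_{M'}(\zeta\circ\gamma)\,d\zeta\wedge\beta=\sum_\gamma\E\int_{M'}\zeta\,d(\zeta\circ\gamma^{-1})\wedge\beta=0. \]

\section{Dynamical Frostman's lemma: proof of Theorem \ref{theorem: Frostman}} \label{section: Frostman}

The random grid below is a variant of an argument of Lindenstrauss and Weiss \cite{LW}.
The use of level sets of the potential comes from \cite[\S4.3]{Tsukamoto potential}, and the final step is Misiurewicz's averaging argument \cite{Misiurewicz}.

Define $\widim'_\eps$ like $\widim_\eps$, but with the \emph{smallest} dimension of a simplex containing $f(x)$.
By \cite[Lemma 3.4]{Tsukamoto potential},
\[ \widim_\eps(\X,\rho_F,S_F\varphi)\leq\widim'_\eps(\X,\rho_F,S_F\varphi)+|F|\var_\eps(\varphi). \]
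Take $s<\mdim_\eps(\X,\Gamma,\varphi)-\var_\eps(\varphi)$ and $\eta>0$.
After passing to a subsequence we have
\begin{equation} \label{eq: width large}
\widim'_\eps(\X,\rho_{F_n},S_{F_n}\varphi)>s|F_n|\qquad\text{for all }n.
\end{equation}
It is enough to find $\mu\in\mathscr{M}^\Gamma(\X)$ with $\idim(\mu,\Phi)+\int\varphi\,d\mu\geq s-\eta$.

By compactness there are a finite set $R\subset\Gamma$ containing the identity and $0<\eps'\leq1$ such that $\|\Phi^R(x)-\Phi^R(y)\|_\infty\leq\eps'$ implies $\rho(x,y)<\eps$.
Write $F=F_n$ and $l=m|RF|$.
For $\omega\in[0,\eps']^l$ and $x\in\X$, let $n_\omega(x)$ be the number of indices $i$ for which the $i$-th coordinate of $\Phi^{RF}(x)$ lies in $\omega_i+\eps'\mathbb{Z}$.

\begin{claim} \label{claim: grid}
For every $\omega$ there is $x\in\X$ with $n_\omega(x)+S_F\varphi(x)\geq s|F|$.
\end{claim}

\begin{proof}
Suppose not. Let $n_{\omega,\tau}(x)$ count the coordinates lying within $\tau$ of their grids.
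By compactness $n_{\omega,\tau}+S_F\varphi<s|F|$ on $\X$ for some $0<\tau<\eps'/2$.
Define a continuous function $g_i:\mathbb{R}\to\mathbb{R}$ as follows.
It sends each point at distance at least $\tau$ from $\omega_i+\eps'\mathbb{Z}$ to the midpoint of its grid interval, and it is affine on the remaining intervals.
It moves points by at most $\eps'/2$.
So $(g_1\times\dots\times g_l)\circ\Phi^{RF}$ is an $\eps$-embedding for $\rho_F$.
It sends $x$ into a face of dimension at most $n_{\omega,\tau}(x)$ of the cubical complex spanned by the midpoints.
Triangulating a finite part of this complex, we contradict (\ref{eq: width large}).
\end{proof}

Cover the range of $\varphi$ by $I$ intervals of the form $[t,t+\eta]$, and choose $\omega$ uniformly at random.
For each of these intervals set
\[ \X_t=\{x\mid S_F\varphi(x)/|F|\in[t,t+\eta]\},\qquad b=\max(s-t-\eta,0). \]
By Claim \ref{claim: grid} there is $t$ such that, with probability at least $1/I$, some $x\in\X_t$ has $n_\omega(x)\geq b|F|$.
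In particular $b|F|\leq l$.
Passing to a subsequence, we assume that $t$ is independent of $n$.

A cube of side $\ell$ contains a point with at least $b|F|$ coordinates on the grids with probability at most $2^l\min(1,\ell/\eps')^{b|F|}$.
Hence every cover of $\Phi^{RF}(\X_t)$ by cubes of sides $\ell_j$ satisfies
\[ \sum_j\ell_j^{\,b|F|}\geq I^{-1}(\eps'/2)^l. \]
Consider the finite forest of dyadic cubes of generations $0,\dots,n$ which meet $\Phi^{RF}(\X_t)$, and give a cube of side $\ell$ the capacity $\ell^{\,b|F|}$.
The max-flow min-cut theorem yields a finitely supported probability measure $\nu_n$ on $\X_t$ for which every atom of $\D_k^{RF}$ $(k\leq n)$ has mass at most $I(2/\eps')^l2^{-kb|F|}$.
Therefore
\begin{equation} \label{eq: all scales}
H_{\nu_n}\left(\D_k^{RF_n}\right)\geq(kb\log2-K)|F_n|\qquad(k\leq n)
\end{equation}
with $K$ independent of $k$ and $n$.

Along a subsequence the measures $\mu_n=|F_n|^{-1}\sum_{\gamma\in F_n}\gamma_*\nu_n$ converge to some $\mu\in\mathscr{M}^\Gamma(\X)$.
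Since $\nu_n$ is carried by $\X_t$, we have $\int\varphi\,d\mu\geq t$.

Fix $k$. Translate the grid defining $\D_k$ to obtain a partition $\mathcal{P}$ whose atoms have $\mu$-null boundaries.
Each atom of one of $\mathcal{P}$ and $\D_k$ meets at most $2^m$ atoms of the other.
Let $E\subset\Gamma$ be finite and nonempty.
The sets $E\gamma$ $(\gamma\in F_n)$ cover all but $o(|F_n|)$ elements of $RF_n$ exactly $|E|$ times.
Concavity of entropy and Shearer's inequality give
\[ \frac{H_{\mu_n}(\mathcal{P}^E)}{|E|}\geq\frac1{|E||F_n|}\sum_{\gamma\in F_n}H_{\nu_n}(\mathcal{P}^{E\gamma})\geq\frac{H_{\nu_n}(\mathcal{P}^{RF_n})}{|F_n|}-o(1). \]
Let $n\to\infty$ and use (\ref{eq: all scales}). Since $E$ is arbitrary,
\[ h_\mu(\D_k)\geq h_\mu(\mathcal{P})-m\log 2\geq kb\log2-K-2m\log2. \]
Hence $\idim(\mu,\Phi)+\int\varphi\,d\mu\geq b+t\geq s-\eta$. This proves Theorem \ref{theorem: Frostman}.

\section{Secant forms and an energy inequality: proofs of Theorems \ref{theorem: singular} and \ref{theorem: genus}} \label{section: secant}

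\subsection{Secant forms}

Give $W\times W$ the almost complex structure $J\oplus J$, again denoted by $J$.
Put $d^cf=-df\circ J$. On a curve, $df\wedge d^cf$ is $|df|^2$ times the area form.
Regard $TW$ as a Hermitian vector bundle, with inner product complex linear in the first variable.
Fix a $\Gamma$-invariant unitary connection $\nabla$ on it.

Fix $0<r_0<1$ smaller than the injectivity radius, and let
\[ V=\{(x,y)\in W\times W\mid\dist(x,y)\leq r_0/2\}. \]
Let $\chi$ be a smooth invariant function supported in $V$ and equal to $1$ where $\dist(x,y)\leq r_0/3$.
Near $V$ we consider $\xi(x,y)=\exp_x^{-1}(y)$, a section of the pull-back of $TW$ by the first projection.
For $0<\eps\leq1/2$ we define
\[ r=\sqrt{|\xi|^2+\eps^2},\qquad\lambda=\chi\log r,\qquad A=\chi\,\frac{\im\langle\nabla\xi,\xi\rangle}{r^2},\qquad\Omega=dA. \]
The forms $\lambda$, $A$ and $\Omega$ are smooth on $W\times W$, supported in $V$ and invariant under the diagonal action.
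Let $\sigma=(\xi,\eps)/r$, a unit section of $TW\oplus\C$.
Let $P$ be the orthogonal projection of $(\nabla\xi,0)/r$ to $(\C\sigma)^\perp$.
It is a vector-valued $1$-form, and it measures the derivative of the complex line $\C\sigma$.

\begin{lemma} \label{lemma: pointwise}
The following hold on $V$, with constants independent of $\eps$.
\begin{enumerate}
\item $|d\lambda|+|A|+|P|\leq C/r$ and $|A-d^c\lambda|\leq C$.
\item After restriction to any complex tangent line of $W\times W$,
\[ \Omega\geq(|P|^2-C)\,\mathrm{vol}. \]
\item After restriction to any complex two-dimensional tangent subspace, $|\Omega|\leq C(1+|P|^2)$, $|J^*\Omega-\Omega|\leq C(1+|P|)$ and
\[ \Omega\wedge\Omega\geq-C(1+|P|^2)\,\mathrm{vol}. \]
\end{enumerate}
In (2) and (3), $|P|$ is the Hilbert--Schmidt norm of the restriction of $P$.
\end{lemma}

\begin{proof}
Where $\dist(x,y)\geq r_0/3$ all the quantities are bounded. So we may assume $\chi=1$.
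On the diagonal $\nabla\xi$ is the complex linear map $(X,Y)\mapsto Y-X$. Hence
\begin{equation} \label{eq: almost holomorphic}
|\nabla\xi|\leq C,\qquad|\nabla^{0,1}\xi|\leq C|\xi|.
\end{equation}
Since $d\lambda=\mathrm{Re}\langle\nabla\xi,\xi\rangle/r^2$, this gives (1).
It also shows that $P=P'+P''$ with $P'$ complex linear and $P''$ antilinear and \emph{bounded}.

We have $A=\im\langle\nabla\sigma,\sigma\rangle$ and $\nabla\sigma=\sqrt{-1}A\sigma+P$.
The curvature of $\nabla$ is bounded, so for unit vectors $X,Y$
\[ \Omega(X,Y)=2\,\im\langle P(Y),P(X)\rangle+O(1). \]
Now (2) follows from
\[ |P(X)|^2+|P(JX)|^2-2\,\im\langle P(JX),P(X)\rangle=|P(JX)-\sqrt{-1}P(X)|^2\leq C. \]

Let $P_j$ be the components of $P$ in a unitary basis.
Then $\Omega=\Omega_0+O(1)$ with $\Omega_0=\sqrt{-1}\sum_jP_j\wedge\overline{P_j}$.
The form $\sqrt{-1}\sum_jP'_j\wedge\overline{P'_j}$ is $J$-invariant and differs from $\Omega_0$ by $O(1+|P|)$.
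This gives the first two estimates of (3). Finally
\[ \Omega_0\wedge\Omega_0=\sum_{j\neq l}\beta_{jl}\wedge\overline{\beta_{jl}},\qquad\beta_{jl}=P_j\wedge P_l. \]
For a $2$-form $\beta$ in complex dimension two, $\beta\wedge\bar\beta$ is the sum of the corresponding products for $\beta^{2,0}$, $\beta^{0,2}$ and $\beta^{1,1}$.
The first two products are nonnegative.
Moreover $\beta_{jl}^{1,1}=P_j'\wedge P_l''+P_j''\wedge P_l'=O(1+|P|)$.
So $\Omega_0\wedge\Omega_0\geq-C(1+|P|^2)\,\mathrm{vol}$, and the same bound follows for $\Omega\wedge\Omega$.
\end{proof}

\subsection{The potential of a curve}

Let $M,M'\in\M_\Lambda$. We let $y$ range over $M$ and $x$ over $W$ or $M'$.
All integrals involving $r$ or $P$ are restricted to $(x,y)\in V$.
Let $P_x$ and $P_y$ be the restrictions of $P$ to $T_xM'$ and $T_yM$.
From now on $|P|^2=|P_x|^2+|P_y|^2$.
Put $L=\log(1/\eps)$ and $a(x)=\area(M\cap B(x,1))$. By (\ref{eq: monotonicity}),
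\begin{equation} \label{eq: r integrals}
\int_Mr^{-1}\leq Ca(x),\qquad\int_Mr^{-2}\leq CL\,a(x).
\end{equation}
For fixed $x$ we have $\int_M\Omega=0$.
For fixed $y$ and a Lipschitz function $G\geq0$ we have $\int_{M'}G\,\Omega=-\int_{M'}dG\wedge A$.
So Lemma \ref{lemma: pointwise} (1) and (2) give
\begin{equation} \label{eq: P integrals}
\int_M|P_y|^2\leq Ca(x),\qquad\int_{M'}G\,|P_x|^2\leq C\int_{M'}\frac{G+|dG|}{r}.
\end{equation}
Here and below, the norm of a form on a curve is the norm of its restriction.

Integration along $y\in M$ defines a smooth function and a smooth $1$-form on $W$:
\[ u=\int_M\lambda\,\Omega,\qquad\vartheta=\int_MA\wedge\Omega. \]
By Stokes' theorem $du=\int_Md\lambda\wedge\Omega$ and $d\vartheta=\int_M\Omega\wedge\Omega$.
On $\C^N$ the function $u$ is essentially Skoda's potential, and $\vartheta$ plays the role of $d^cu$.
We denote by $e$ the restriction of the error $\vartheta-d^cu$ to $M'_\reg$.

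\begin{lemma} \label{lemma: potential}
We have
\[ \left|u(x)+\int_Mr^{-2}\right|\leq Ca(x),\qquad|e(x)|\leq C\int_M\frac{1+|P|}{r}. \]
\end{lemma}

\begin{proof}
By Stokes' theorem, Lemma \ref{lemma: pointwise} (1) and (\ref{eq: r integrals}),
\[ u=-\int_Md\lambda\wedge A=-\int_M|d\lambda|^2+O(a). \]
Let $Y\in T_yM$ be a unit vector. Where $\chi=1$ we have
\[ |\nabla_Y\xi|^2r^{-2}=|P(Y)|^2+d\lambda(Y)^2+A(Y)^2,\qquad|\nabla_Y\xi|=1+O(r). \]
So $|d\lambda|^2=r^{-2}-|P(Y)|^2+O(1/r)$ on $M$. This is trivially true on the rest of $V$ as well.
The first estimate now follows from (\ref{eq: r integrals}) and (\ref{eq: P integrals}).

Since $J$ acts on $T_yM$ as a rotation, $d^cu=\int_Md^c\lambda\wedge J^*\Omega$. Hence
\[ e=\int_M\bigl((A-d^c\lambda)\wedge\Omega+d^c\lambda\wedge(\Omega-J^*\Omega)\bigr). \]
Apply Lemma \ref{lemma: pointwise} (1) and (3) on $T_xM'\times T_yM$, using $|P|^2\leq C|P|/r$.
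\end{proof}

In the rest of the paper $\eps_k=2^{-k}$ and $L_k=k\log2$.
We write $u_k$ and $e_k$ for $u$ and $e$ with $\eps=\eps_k$ and $M'=M_k$.

\begin{lemma} \label{lemma: error}
Let $M_k\to M$ strongly.
\begin{enumerate}
\item In a standard chart, $u_k(z,v_k(z))-2\pi\log(|v_k(z)|+\eps_k)$ is bounded uniformly in $z\in\mathbb{D}_2$ and large $k$.
\item The numbers $L_k^{-1}\int_{M_k}\zeta|e_k|^2$ are at most $C\Lambda^3$ and tend to zero.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof the constants implicit in $O(\cdot)$ may depend on $M$ and the chart, but not on $k$.
Let $x=(z,v_k(z))$ with $z\in\mathbb{D}_2$, and put $b=|v_k(z)|+\eps_k$.
Points of $M$ outside the chart stay at a definite distance from $x$ and contribute $O(1)$ to the integrals of Lemma \ref{lemma: potential}.
For $y=(z',0)$ the number $r$ is comparable to $|z-z'|+b$.

(1) Let $x'$ be the point of $M$ nearest to $x$, and let $t$ be the distance in $M$ from $x'$ to $y$.
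Then $r^2=(\dist(x,x')^2+\eps_k^2+t^2)(1+O(r))$, and $\dist(x,x')$ is comparable to $|v_k(z)|$.
Integrating in polar coordinates around $x'$ gives $\int_Mr^{-2}=2\pi\log(1/b)+O(1)$.
Now use Lemma \ref{lemma: potential}.

(2) We first show that for all $p\in W$ and $0<s\leq1$
\begin{equation} \label{eq: small ball}
\int_{M_k\cap B(p,s)}|e_k|^2\leq C\Lambda^3L_k\,s.
\end{equation}
By the Cauchy--Schwarz inequality, $|e_k|^2\leq C\Lambda L_k\int_M(1+|P_y|^2+|P_x|^2)$.
Integrate the last integral over $x\in M_k\cap B(p,s)$.
The terms $1+|P_y|^2$ contribute at most $C\Lambda^2s^2$.
For $|P_x|^2$, the points $y\in M\cap B(p,2\sqrt s)$ have area at most $C\Lambda s$, and for each of them $\int_{M_k}|P_x|^2\leq C\Lambda$ by (\ref{eq: P integrals}).
For the other $y$ we have $|P_x|^2\leq C/s$.
Both parts contribute at most $C\Lambda^2s$.
This proves (\ref{eq: small ball}) and the bound $C\Lambda^3$.

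Only finitely many singular points of $M$ lie in $\supp\zeta$.
By (\ref{eq: small ball}), it remains to show that $\int|e_k|^2=O(1)$ over the part $|z|<1$ of a standard chart.

Let $\ell\subset T_xW$ be the complex line spanned by $\partial/\partial(\mathrm{Re}\,z)$.
In the chart $\xi=(z'-z,-v_k(z))+O(r^2)$, so $\sigma$ lies within $O(b/r+r)$ of $\ell$.
As $\ell$ is a complex line, its unit vectors lie within the same distance of $\C\sigma$.
If $X$ is a unit vector of $T_xM_k$ or of $T_yM$, then $\nabla_X\xi$ lies within $O(|dv_k(z)|+r)$ of $\ell$.
Therefore
\[ |P|=O\left(1+\frac b{r^2}+\frac{|dv_k(z)|}r\right),\qquad|e_k(x)|=O\left(1+|dv_k(z)|\log\frac2b\right). \]
Let $h$ be a real component of $v_k$. Then $\log^2(2/b)=O(G'(h))$, where $G(t)=\int_0^t(|s|+\eps_k)^{-1/2}ds$.
Take a smooth $\phi\geq0$ supported in $\mathbb{D}_2$ and equal to $1$ on $\mathbb{D}_1$. Then
\[ \int\phi\,G'(h)|dh|^2=-\int G(h)\,\mathrm{div}(\phi\,\mathrm{grad}\,h)=O(1), \]
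because $G(h)$ and the $C^2$-norm of $h$ are bounded. Summing over the components $h$ finishes the proof.
\end{proof}

\subsection{The energy inequality}

For $j=1,2$ we define functions on $W$ by
\[ f_k^{(j)}=\min\left\{1,\ \max\left\{0,\ j+\frac{u_k}{2\pi L_k}\right\}\right\}. \]

\begin{proposition} \label{prop: energy}
There is a constant $C_0$, independent of $\Lambda$, with the following property.
Let $M,M_1,M_2,\dots$ be random elements of $\M_\Lambda$ such that each $(M,M_k)$ is a stationary pair and $M_k\to M$ strongly almost surely.
Then for $f_k=f_k^{(1)}$ or $f_k^{(2)}$
\[ \E\left(L_k\int_{M_k\cap Q'}|df_k|^2\right)\leq C_0\,\E\left(\alpha(M)\int_{M_k}\zeta f_k\right)+o(1)\qquad(k\to\infty). \]
\end{proposition}

\begin{proof}
Fix $k$, drop it from the notation and write $M'=M_k$.
Almost everywhere on $M'$ we have $df\wedge d^cu=2\pi L|df|^2\,\mathrm{vol}$.
By Lemma \ref{lemma: pointwise} (3) and (\ref{eq: P integrals}), on $M'$
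\[ d\vartheta\geq-C\left(a+\int_M|P_x|^2\right)\mathrm{vol}. \]
For fixed $\eps$ and $\Lambda$ the form $f\vartheta$ has uniformly bounded Lipschitz norm.
Applying (\ref{eq: Stokes}) to it, we get
\[ 2\pi L\langle|df|^2\rangle\leq\langle|df||e|\rangle+C\langle af\rangle+C\left\langle f\int_M|P_x|^2\right\rangle. \]
For the last term, use (\ref{eq: P integrals}) with $G=\zeta f$ and integrate over $y\in M$ by (\ref{eq: r integrals}):
\[ \int_{M'}\zeta f\int_M|P_x|^2\leq C\int_{M'}a\,\bigl(\zeta|df|+(\zeta+|d\zeta|)f\bigr). \]
By (\ref{eq: comparison}) the expectation of this is at most $C\langle a|df|\rangle+C\langle af\rangle$.
Since $|df|(|e|+Ca)\leq L|df|^2+L^{-1}(|e|+Ca)^2$, we obtain
\[ L\langle|df|^2\rangle\leq C\langle af\rangle+L^{-1}\langle(|e|+Ca)^2\rangle. \]
The last term tends to zero as $k\to\infty$, by Lemma \ref{lemma: error} (2) and dominated convergence.
We have $a\leq\alpha(M)$ on $\supp\zeta$. Now apply (\ref{eq: comparison}) with $K=Q'$.
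\end{proof}

\subsection{Proof of Theorem \ref{theorem: singular}}

\begin{theorem}[$\supset$ Theorem \ref{theorem: singular}] \label{theorem: singular refined}
For every $\mu\in\mathscr{M}^\Gamma(\M_\Lambda)$,
\[ \int\sum_{p\in\sing(M)\cap Q'}\theta(p)\,d\mu(M)\leq C\int\psi\,d\mu. \]
\end{theorem}

\begin{proof}
Let $M$ have law $\mu$. Take $M_k=M$ and $f_k=f_k^{(2)}$.
By Lemma \ref{lemma: error} (1), $f_k\to1$ locally uniformly on $M_\reg$.

Let $p\in\sing(M)\cap Q'$. For $x\in B(p,\eps_k)$ we have $r\leq\dist(p,y)+2\eps_k$.
So (\ref{eq: density}) and Lemma \ref{lemma: potential} give $u_k(x)\leq-(2\pi\theta(p)-o(1))L_k$.
Since $\theta(p)\geq2$, the supremum of $f_k$ on $B(p,\eps_k)$ tends to zero.

Around a point of $\iota^{-1}(p)$ of multiplicity $m$, the preimage of $B(p,\eps_k)$ contains a disc of radius comparable to $\eps_k^{1/m}$.
By (\ref{eq: capacity}), a small fixed disc around that point carries energy at least $(2\pi m-o(1))/L_k$. Thus
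\[ \liminf_{k\to\infty}L_k\int_{M\cap Q'}|df_k|^2\geq2\pi\sum_{p\in\sing(M)\cap Q'}\theta(p). \]
By Fatou's lemma and Proposition \ref{prop: energy}, the expectation of the left-hand side is at most $C_0\int\alpha^2d\mu$.
Now use (\ref{eq: alpha}).
\end{proof}

\subsection{Proof of Theorem \ref{theorem: genus}}

Let $\Gamma$ be trivial and $D=W$.
A simple map is injective outside a finite set \cite{MW}, so $M=\iota(\Sigma)$ is a $J$-curve parametrized by $\iota$.
Let $b$ be the sum of $m-1$ over the points of $\Sigma$.
Theorem \ref{theorem: singular refined} for the Dirac measure at $M$ gives $b\leq C\area(M)^2$.

By Stokes' theorem $\int_{M\times M}\Omega\wedge\Omega=0$.
Lemma \ref{lemma: pointwise} (3) and (\ref{eq: P integrals}) bound the negative part of the integrand. Hence, for every $\eps$,
\begin{equation} \label{eq: total variation}
\int_{M\times M}|\Omega\wedge\Omega|\leq C\area(M)^2.
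\end{equation}

The connection $\nabla$ induces a connection on the line bundle $TM_\reg$.
Let $t$ be the tautological section on the total space of this bundle, and let $\varpi=\im\langle\nabla t,t\rangle/|t|^2$ be the angular form.
Then $d\varpi=-\kappa$ for a real $2$-form $\kappa$ on $M_\reg$, the curvature.
Consider $\Psi_\eps(x,t)=(x,\exp^M_x(\eps t))$.
For small $\eps$ this embeds any given compact subset of $TM_\reg$ into $M\times M$, and $\eps^{-1}\xi\circ\Psi_\eps\to t$ smoothly there.
So
\[ \Psi_\eps^*A\to H\varpi,\qquad\Psi_\eps^*(\Omega\wedge\Omega)\to-2H\,dH\wedge\varpi\wedge\kappa,\qquad H=\frac{|t|^2}{1+|t|^2}. \]
Integrating along the fibers and using (\ref{eq: total variation}), we get
\[ 2\pi\int_{M_\reg}|\kappa|\leq C\area(M)^2. \]

Take a vector field $Z$ on $\Sigma$ with nondegenerate zeros, none of which lies over $\sing(M)$.
Let $\beta$ be the pull-back of $\varpi$ by $d\iota(Z)$, so that $d\beta=-\kappa$.
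The integral of $\beta$ over a shrinking circle tends to $2\pi$ times the index at a zero of $Z$.
By the local form of $\iota$, it tends to $2\pi(m-1)$ at a point over $\sing(M)$.
Stokes' theorem and the Poincar\'e--Hopf theorem give
\[ \frac1{2\pi}\int_{M_\reg}\kappa=2-2\,\mathrm{genus}(\Sigma)+b. \]
Since $\area(M)\geq c$, Theorem \ref{theorem: genus} follows.

\section{Sampling random curves: proof of Theorem \ref{theorem: Ruelle}} \label{section: Ruelle}

\subsection{Sample points}

Put $C_1=C_0+1$.
A \textbf{piece} of $M$ is a connected component of $M_\reg\cap Q'$ which meets $Q$.
The closure of a piece in $Q'$ is the image of a component of $\iota^{-1}(Q')$, so it is a $J$-curve in $Q'$.
By monotonicity each piece has area at least $c$.
Thus the number of pieces is at most $(\alpha(M)/c)^2$.

A \textbf{sample set} of $M$ is a set $S$ consisting of exactly $\lceil C_1\alpha(M)\area(\Pi)\rceil$ points of each piece $\Pi$.
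It satisfies
\begin{equation} \label{eq: number of samples}
|S|\leq C\alpha(M)^2.
\end{equation}

\begin{lemma} \label{lemma: sampling}
Let $M_k\to M$ strongly, and let $f_k=f_k^{(1)}$.
\begin{enumerate}
\item Suppose that in a standard chart $f_k(z,v_k(z))$ tends to a constant $\tau$ in $L^1(\mathbb{D}_2)$.
Then $\sup_{\mathbb{D}_1}|v_k|\leq\eps_k^{1-\tau-o(1)}$.
\item Let $S$ be a sample set of $M$, and suppose $\dist(p,M_k)\leq\eps_k$ for all $p\in S$ and all $k$. Then
\[ \limsup_{k\to\infty}\left(C_1\alpha(M)\int_{M_k}\zeta f_k-L_k\int_{M_k\cap Q'}|df_k|^2\right)\leq0. \]
\end{enumerate}
The same statements hold along subsequences.
\end{lemma}

\begin{proof}
(1) By Lemmas \ref{lemma: chart} (3) and \ref{lemma: error} (1), uniformly on $\mathbb{D}_2$,
\begin{equation} \label{eq: f and h}
f_k(z,v_k(z))=\frac1{L_k}\log\left(1+\frac{|h_k(z)|}{\eps_k}\right)+o(1).
\end{equation}
The first term on the right is subharmonic.
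By the mean value inequality on discs of radius $1$, it is at most $\tau+o(1)$ on $\mathbb{D}_1$. This proves (1).

(2) Pass to a subsequence realizing the upper limit.
The first term is bounded, so we may assume that $L_k\int_{M_k\cap Q'}|df_k|^2$ is bounded.
Then the energy of $f_k$ on $M_k\cap Q'$ tends to zero.
By the Poincar\'e inequality, along a further subsequence there is a constant $\tau_\Pi\in[0,1]$ for each piece $\Pi$ such that $f_k\to\tau_\Pi$ in $L^2$ in every standard chart contained in $Q'$ and centered on $\Pi$.
By (\ref{eq: monotonicity}), small balls around the singular points carry uniformly small area. Hence
\begin{equation} \label{eq: area limit}
\lim_{k\to\infty}\int_{M_k}\zeta f_k=\sum_\Pi\tau_\Pi\int_\Pi\zeta\leq\sum_\Pi\tau_\Pi\area(\Pi).
\end{equation}

Take disjoint standard charts in $Q'$ centered at the points of $S$.
Consider the one at $p\in S\cap\Pi$, and put $\tau=\tau_\Pi$.
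The hypothesis gives $|h_k(0)|=O(\eps_k)$, and (1) gives $\sup_{\mathbb{D}_1}|h_k|\leq\eps_k^{1-\tau-o(1)}$.
Let $\eta>0$. By the Cauchy estimate, $|h_k(z)|=O(\eps_k)$ for $|z|\leq\eps_k^{\tau+\eta}$.
By (\ref{eq: f and h}), $f_k=o(1)$ on this disc.
On the other hand, there are circles with radii in $[1/2,1]$ on which the mean of $f_k$ tends to $\tau$.
The coordinate $z$ is asymptotically conformal on $M_k$.
So (\ref{eq: capacity}) shows that the chart carries energy at least
\[ \frac1{L_k}\left(\frac{2\pi\tau^2}{\tau+\eta}-o(1)\right). \]
Summing over $S$ and letting $\eta\to0$, we get
\[ \liminf_{k\to\infty}L_k\int_{M_k\cap Q'}|df_k|^2\geq2\pi\sum_\Pi\tau_\Pi|S\cap\Pi|\geq C_1\alpha(M)\sum_\Pi\tau_\Pi\area(\Pi). \]
Together with (\ref{eq: area limit}) this proves (2).
\end{proof}

\subsection{Proof of Theorem \ref{theorem: Ruelle}}

Fix $\mu\in\mathscr{M}^\Gamma(\X)$ and $0<\delta<1$.

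First we choose sample sets measurably.
By (\ref{eq: density}), the condition $x\in\sing(M)$ is Borel in $(M,x)$.
So the compact sets
\[ \{x\in M\mid\dist(x,\sing(M)\cup(W\setminus Q'))\geq1/n\} \]
are Borel functions of $M$.
Two points lie in the same component of $M_\reg\cap Q'$ exactly when they lie in the same component of one of these sets.
It follows that ``$S$ is a sample set of $M$'' is a Borel condition on $(M,S)$.
(A condition on all pieces can be tested on the pieces through almost every point of $M\cap Q$.)
By the Jankov--von Neumann selection theorem \cite[Theorem 18.1]{Kechris}, there is a Borel map $M\mapsto S(M)$ which gives a sample set for $\mu$-almost every $M$ and the empty set otherwise.

Partition $Q'$ into at most $C2^{2Nk}$ Borel cells of diameter at most $\eps_k$.
The pairs $(M,\|M\|)$, $M\in\M_\Lambda$, lie in a compact metric space in which convergence of such pairs is strong convergence.
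Take Borel partitions $\mathcal{R}_k$ of this space with at most $k$ atoms and with mesh tending to zero.
Let $\mathcal{Q}_k$ be the finite partition of $\X$ which records
\begin{itemize}
\item the number $|S(M)|$ and the set of cells meeting $S(M)$,
\item the atom of $\mathcal{R}_k$ containing $(M,\|M\|)$.
\end{itemize}
The number $|S(M)|$ is bounded, and when it equals $n$ there are at most $(C2^{2Nk})^n$ possible sets of cells.
By (\ref{eq: number of samples}) and (\ref{eq: alpha}),
\begin{equation} \label{eq: cost}
\limsup_{k\to\infty}\frac{H_\mu(\mathcal{Q}_k)}{L_k}\leq2N\int|S(M)|\,d\mu\leq C\int\psi\,d\mu.
\end{equation}

Let $\mathcal{G}_k$ be the invariant $\sigma$-algebra generated by the translates of $\mathcal{Q}_k$.
Let $M$ have law $\mu$, and let $M_k$ be a conditionally independent copy of $M$ given $\mathcal{G}_k$.
We realize all the $M_k$ on one probability space.
Each $(M,M_k)$ is a stationary pair, and almost surely $M$ and $M_k$ lie in the same atom of $\mathcal{Q}_k$.
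So almost surely $M_k\to M$ strongly and $\dist(p,M_k)\leq\eps_k$ for all $p\in S(M)$.

\begin{claim} \label{claim: recovery}
For $p\in\mathcal{N}_\delta$ and $\eta>0$,
\[ \limsup_{k\to\infty}\mathbb{P}\left(|\Phi_p(M)-\Phi_p(M_k)|>\eps_k^{1-\eta}\right)\leq q_p, \]
where $q_p=\mathbb{P}\left(\dist(p,\sing(M))\leq\delta\right)$.
\end{claim}

\begin{proof}
Put $f_k=f_k^{(1)}$, $I_k=\int_{M_k}\zeta f_k$ and $E_k=L_k\int_{M_k\cap Q'}|df_k|^2$.
The positive part of $C_1\alpha(M)I_k-E_k$ is bounded, and it tends to zero almost surely by Lemma \ref{lemma: sampling} (2).
Combining this with Proposition \ref{prop: energy},
\[ (C_0+1)\,\E(\alpha(M)I_k)\leq\E E_k+o(1)\leq C_0\,\E(\alpha(M)I_k)+o(1). \]
Hence $\E(\alpha(M)I_k)\to0$.
If $\alpha(M)=0$ then $M\cap Q'=\emptyset$, and $I_k=0$ for large $k$.
So the bounded random variables $I_k$ tend to zero in probability, and $\langle f_k\rangle\to0$.

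By (\ref{eq: comparison}), every subsequence has a further subsequence along which, almost surely, $\int_{M_k\cap K}f_k\to0$ for all compact $K\subset W$.
Along it, Lemma \ref{lemma: sampling} (1) applies with $\tau=0$ in every standard chart.
Suppose $\dist(p,\sing(M))>\delta$.
Then $M\cap\overline{B(p,\delta)}$ is covered by the parts $|z|<1$ of finitely many standard charts, and so is $M_k\cap\overline{B(p,\delta)}$ for large $k$.
In these charts $|v_k|\leq\eps_k^{1-o(1)}$.
Therefore $|\Phi_p(M)-\Phi_p(M_k)|\leq\eps_k^{1-o(1)}$, and the claim follows.
\end{proof}

Let $Z_p$ and $Z_p'$ be the dyadic intervals of length $\eps_k$ containing $\Phi_p(M)$ and $\Phi_p(M_k)$.
By conditional independence,
\[ H_\mu(\D_k\mid\mathcal{G}_k)\leq\sum_{p\in\mathcal{N}_\delta}H(Z_p\mid\mathcal{G}_k,Z_p')\leq\sum_{p\in\mathcal{N}_\delta}H(Z_p\mid Z_p'). \]
Let $q_{p,k}$ be the probability of the event in Claim \ref{claim: recovery}.
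Conditioning on whether that event occurs, we get
\[ H(Z_p\mid Z_p')\leq\log2+\log\left(2\eps_k^{-\eta}+3\right)+q_{p,k}\log\left(\eps_k^{-1}+1\right). \]
Divide by $L_k$. Let $k\to\infty$ and then $\eta\to0$:
\[ \limsup_{k\to\infty}\frac{H_\mu(\D_k\mid\mathcal{G}_k)}{L_k}\leq\sum_{p\in\mathcal{N}_\delta}q_p. \]
A closed ball of radius $\delta$ contains at most $C$ points of $\mathcal{N}_\delta$, and every point within $\delta$ of $\mathcal{N}_\delta$ lies in $Q'$.
So Theorem \ref{theorem: singular refined} gives
\begin{equation} \label{eq: remainder}
\limsup_{k\to\infty}\frac{H_\mu(\D_k\mid\mathcal{G}_k)}{L_k}\leq C\,\E|\sing(M)\cap Q'|\leq C\int\psi\,d\mu.
\end{equation}

For every nonempty finite $E\subset\Gamma$ we have
\[ h_\mu(\D_k)\leq h_\mu(\mathcal{Q}_k^E)+H_\mu(\D_k\mid\mathcal{Q}_k^E),\qquad h_\mu(\mathcal{Q}_k^E)=h_\mu(\mathcal{Q}_k)\leq H_\mu(\mathcal{Q}_k). \]
Letting $E$ increase to $\Gamma$, we obtain $h_\mu(\D_k)\leq H_\mu(\mathcal{Q}_k)+H_\mu(\D_k\mid\mathcal{G}_k)$.
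Now (\ref{eq: cost}) and (\ref{eq: remainder}) give
\[ \idim(\mu,\Phi_\delta)\leq C\int\psi\,d\mu. \]
This proves Theorem \ref{theorem: Ruelle}, and with it Theorem \ref{main theorem}.

\end{document}
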